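\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\dv}{div}

\title[Continuation Past a Splash for a Compressible Gas]{Continuation Past a Splash for the Motion of a Compressible Gas with Physical Vacuum Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We continue solutions of the isentropic Euler equations past the time at which two pieces of a physical vacuum boundary collide. The result holds for every adiabatic exponent $\gamma>1$ and without symmetry, provided that the flow is analytic near the point of contact and the closing speed is positive. The continuation is a piecewise smooth entropy solution, in which two shocks and a vortex sheet emerge from the vacuum and form a layer of thickness of order $t^{1+1/\gamma}$. We construct it in Lagrangian coordinates, using a Laplace transform in a negative power of time that turns the wave equation in the layer into an elliptic problem.
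\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An isentropic gas in $\R^n$, with density $\rho\ge 0$ and velocity $u$, obeys Euler's equations:
\begin{equation}\label{euler}
\pa_t\rho+\dv(\rho u)=0,\qquad \pa_t(\rho u)+\dv(\rho u\otimes u)+\nabla_x p=0 .
\end{equation}
We take a polytropic pressure law with exponent $\gamma>1$, and we scale the density so that:
\[
p=\frac{\rho^\gamma}{\alpha+1},\qquad h=\rho^{\gamma-1},\qquad\text{where}\quad \alpha=\frac1{\gamma-1}.
\]
Then $dp=\rho\,dh$, so $h$ is the enthalpy, and $\alpha+1=\gamma\alpha$. A bounded weak solution is called \emph{admissible} if, in the sense of distributions:
\begin{equation}\label{energy}
\pa_t\big(\tfrac12\rho|u|^2+\alpha p\big)+\dv\big((\tfrac12|u|^2+h)\rho u\big)\le 0 .
\end{equation}
Where the flow is smooth and $\rho>0$, \eqref{euler} is equivalent to:
\begin{equation}\label{hu}
(\pa_t+u\cdot\nabla_x)h+(\gamma-1)h\dv u=0,\qquad (\pa_t+u\cdot\nabla_x)u+\nabla_x h=0 .
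\end{equation}
If the gas occupies the region $\{h>0\}$ and $\nabla_x h\neq0$ on its boundary, that boundary is called a \emph{physical vacuum}. The well-posedness theory for this free boundary problem stops at a \emph{splash}, that is, when two bodies of gas, or two parts of one body, touch. We want to determine the flow after that time.

Put the contact at $(t,x)=(0,0)$, and write $x=(y,z)\in\R^{n-1}\times\R$ and $u=(v,w)$ accordingly. Near the origin there are two incoming flows $(h_\sigma,u_\sigma)$, $\sigma=\pm$, with densities $\rho_\sigma=\max(h_\sigma,0)^\alpha$. The flow with $\sigma=+$ lies above the other one:
\begin{equation}\label{pv}
h_\sigma(0)=0,\qquad \pa_yh_\sigma(0)=0,\qquad g_\sigma=\sigma\pa_zh_\sigma(0)>0 .
\end{equation}
We assume that the closing speed is positive:
\begin{equation}\label{closing}
U=w_-(0)-w_+(0)>0 .
\end{equation}
By \eqref{hu} we have $\pa_th_\sigma(0)=-\sigma g_\sigma w_\sigma(0)$. By the implicit function theorem the \emph{edge} $\{h_+=h_-=0\}$ is therefore a graph $t=\tau(y)$, $z=z_*(y)$, where $\tau$, $z_*$ and their gradients $\tau'$, $z_*'$ vanish at $y=0$. We let:
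\[
s=t-\tau(y)
\]
be the time since contact above the point $y$. The \emph{overlap} $\{h_+>0,\ h_->0\}$, which both flows would occupy if they did not interact, lies over the set $s>0$. Finally, we define positive numbers $U_\pm$, $p_0$, $H_0$ by balancing the ram pressures of the two flows:
\begin{equation}\label{ram}
U_++U_-=U,\qquad g_+^\alpha U_+^{\alpha+2}=g_-^\alpha U_-^{\alpha+2}=p_0,\qquad H_0^{\alpha+1}=(\alpha+1)p_0 .
\end{equation}

We prove the following.

\begin{theorem}\label{main}
Let $n\ge2$ and $\gamma>1$. Let $(h_\pm,u_\pm)$ be real analytic solutions of \eqref{hu} near the origin which satisfy \eqref{pv}--\eqref{closing}. Then in a neighborhood of the origin there are a bounded admissible solution $(\rho,u)$ of \eqref{euler}, and functions $S^-<Z^0<S^+$ of $(t,y)$, defined and real analytic for $s>0$, with the following properties.
\begin{enumerate}
\item[(i)] The graphs of $S^\pm$ and $Z^0$ lie in the overlap. For $s\le0$ the solution consists of the two incoming flows with vacuum between them. For $s>0$ it equals $(\rho_\sigma,u_\sigma)$ where $\sigma(z-S^\sigma)>0$.
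\item[(ii)] In the layer between $z=Z^0$ and $z=S^\sigma$ the density is positive, and $(\rho,u)$ is $C^1$ up to $S^\sigma$ and continuous up to $Z^0$. The surfaces $z=S^\pm$ are compressive shocks. The surface $z=Z^0$ moves with the gas on both sides, and the pressure is continuous across it.
\item[(iii)] As $(s,y)\to0$ we have, uniformly across that layer:
\[
\frac{h}{s^{1/\gamma}}\to H_0,\qquad u\to\big(v_\sigma(0),\,w_\sigma(0)+\sigma U_\sigma\big),\qquad
\frac{\sigma(S^\sigma-Z^0)}{s^{1+1/\gamma}}\to\frac{H_0}{(\alpha+1)^2U_\sigma}.
\]
\end{enumerate}
\end{theorem}

There is no smallness assumption, and no condition on the vorticity, on the curvatures of the boundaries, or on the slip $v_+(0)-v_-(0)$. When the slip is not zero, $Z^0$ is a vortex sheet. The compression ratio $\rho/\rho_\sigma$ across each shock is of order $s^{-1/\gamma}$, so it is unbounded at the edge.

The incoming flows are changed only inside the overlap, so the theorem applies to whole bodies. Let $\Omega\subset\R^n$ be a bounded open set with analytic boundary, not necessarily connected. Let $\eta_0:\overline\Omega\to\R^n$ be an analytic immersion, which is one-to-one except that two boundary points $P_\pm$ are both mapped to $0$. Let $h_0,u_0$ be analytic on $\overline\Omega$, with $h_0>0$ in $\Omega$, and with $h_0=0$ and $dh_0\ne0$ on $\pa\Omega$. We regard them as data on $\eta_0(\Omega)$.

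\begin{cor}\label{global}
Suppose that $u_0(P_-)-u_0(P_+)$ has a positive component along the outward normal of the piece of boundary through $\eta_0(P_-)$. Then for some $T>0$ there is a bounded admissible solution on $(-T,T)\times\R^n$ with these data at $t=0$. For $t<0$ it is an analytic physical vacuum solution with embedded boundary. For $t>0$ it is piecewise smooth, with the structure described in Theorem \ref{main}. Its total energy satisfies, as $t\to0^+$:
\begin{equation}\label{loss}
E(0)-E(t)=\big(1+o(1)\big)\frac{Up_0}{2(\alpha+1)}\int_{\tau(y)<t}\big(t-\tau(y)\big)^{\alpha+1}dy .
\end{equation}
\end{cor}

This covers, for instance, every non-grazing first contact of two of the affine ellipsoidal clouds of \cite{Sid}. For $n=2$ and $\gamma=2$ it describes the merging of two wet regions for the shallow water equations. By reflection we also obtain the impact of a gas on a flat wall, see Section \ref{proofsec}.

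The result has two limitations. First, we need analyticity near the contact. For $n\ge3$ a vortex sheet is unstable at every Mach number \cite{FM}, so we do not expect this structure for all smooth data, but we do not prove that it fails. Second, we prove uniqueness only in the class in which the solution is constructed, see Theorem \ref{exist}. Admissible solutions with shocks are in general not unique \cite{CDK}.

Local well-posedness for the physical vacuum problem in three dimensions is due to Coutand--Shkoller \cite{CS12} and Jang--Masmoudi \cite{JM}. Ifrim--Tataru \cite{IT} and Liu--Luo \cite{LL} proved low regularity results and continuation criteria, and both papers explicitly exclude the case in which two gas bubbles touch. Splash singularities were first constructed for water waves in \cite{CCFGG}, and Coutand--Shkoller \cite{CS14} pointed out that they also occur for a gas in physical vacuum. To our knowledge, a piecewise smooth continuation past such a splash has not been constructed before.

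In one dimension, compensated compactness gives entropy solutions with vacuum \cite{DiP,LPS} but does not describe them, and Miroshnikov--Young \cite{MY} gave an exact solution in which a vacuum is closed by centered compression waves. Kushnir--Katz \cite{KK} studied planar self-similar solutions for the head-on collision of two identical stars. They use the non-isentropic equations, for which the sound speed is unbounded at the contact surface, and our theorem does not cover that model. In several dimensions, convex integration gives weak solutions for dense sets of data \cite{CVY}, but they are not piecewise smooth. Curved wave patterns were constructed by Majda \cite{Maj} and Jia--Luo \cite{JL1}, and by Harabetian \cite{Har} for analytic data, which is the work closest to ours. In these papers the density is bounded below. Jia--Luo \cite{JL2} also constructed two-dimensional rarefaction waves that open a vacuum. Here a vacuum closes, and the shocks start from zero density.

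\subsection{The setup for the proof}
The gas that reaches the shocks has density of order $s^\alpha$ and speed of order one, so the pressure behind them is of order $s^\alpha$. With $\ve=s^{1/(2\gamma)}$, the sound speed in the layer is then of order $\ve$ and the thickness is of order $s\ve^2$. Sound crosses the layer about $1/\ve$ times while $s$ doubles. In a mass coordinate $\mu\in[0,1]$, the correction $Q$ to the enthalpy satisfies a wave equation of the form:
\[
\pa_\mu^2Q=c\,(\ve s\pa_s)^2Q+\dots,\qquad c>0.
\]
This has an irregular singularity at $s=0$, so we cannot expect a convergent series as in \cite{Har}. However, in a variable $\theta$ proportional to $1/\ve$ it has constant coefficients. We look for solutions that are superpositions of $e^{-\theta\xi}$, $\xi\ge0$, and for these it becomes an elliptic equation in $\mu$, which gains a power of $\xi$. The transport equations gain a power of $\xi$ as well. We choose the norms so that a tangential derivative $s\pa_y$ costs one power of $\xi$, with a small constant. There is then no loss of derivatives, and the problem is solved by contraction.

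Solving nonlinear PDE in convolution algebras of Laplace transforms is the method of Costin--Tanveer \cite{CT}. Our weights encode the shrinking domains of the abstract Cauchy--Kovalevskaya theorem \cite{Nis}, and taking the supremum inside the sum over frequencies follows Chemin--Lerner \cite{CL}. As is done for liquids in \cite{Lin,GLL}, we determine the enthalpy from a Dirichlet problem in Lagrangian coordinates. Here the Dirichlet data are themselves unknown, and they are found from an equation for the motion of the layer as a whole.

\section{Lagrangian coordinates and the jump conditions}

\subsection{The equations in the layers}
We work on one side $\sigma$ of the sheet and usually drop this index. We label a particle by the value $a\in(0,s]$ that $s$ had when the particle crossed the shock, and we keep $y$ as an Eulerian coordinate. The particles with label $a$ form a surface $z=Z(s,y,a)$. The shock is $S(s,y)=Z(s,y,s)$ and the sheet is $Z^0(s,y)=Z(s,y,0)$. At fixed $a$, the horizontal gradient at fixed time and the material derivative are:
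\[
\nabla=\pa_y-\tau'\pa_s,\qquad D=\pa_s+v\cdot\nabla=J\pa_s+v\cdot\pa_y,\qquad\text{where}\quad J=1-v\cdot\tau' .
\]
Let $N$ be the mass per unit of $y$ and $a$. Euler's equations become:
\begin{gather}
w=DZ,\qquad \sigma\pa_aZ=N/\rho,\label{kin}\\
\pa_s(JN)+\dv_y(Nv)=0,\label{mass}\\
Dv+\nabla h+(Dw)\nabla Z=0,\qquad \pa_ah+(Dw)\,\pa_aZ=0 .\label{mom}
\end{gather}
Indeed, \eqref{mass} says that $\pa_s(\rho\,\pa_aZ)+\nabla\cdot(\rho v\,\pa_aZ)=0$, and \eqref{mom} follows from $\pa_zh=\pa_ah/\pa_aZ$ and $\nabla h=\pa_yh|_{t,z}+\pa_zh\,\nabla Z$. Conversely, if $Z$ is $C^2$, the other unknowns are $C^1$ and $N,\rho>0$, then \eqref{kin}--\eqref{mom} give a classical solution of \eqref{euler} in the region swept out by the surfaces.

Since $\pa_sS=\pa_sZ+\pa_aZ$ and $\pa_yS=\pa_yZ$ at $a=s$, \eqref{kin} gives the mass flux through the shock:
\begin{equation}\label{flux}
\sigma\rho\,(\pa_sS-u\cdot\nu)=JN\quad\text{at } a=s,\qquad\text{where}\quad \nu=(-\nabla S,1).
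\end{equation}

\subsection{The jump conditions}
On the shock we set $\U=\sigma(\pa_sS-u_\sigma\cdot\nu)$ and $j=\rho_\sigma\,\U$. If $j>0$, the Rankine--Hugoniot conditions for the state $(\rho,u)$ behind the shock are:
\begin{equation}\label{RH}
|\nu|^2(p-p_\sigma)=j\,\U-j^2/\rho,\qquad u=u_\sigma+\sigma(p-p_\sigma)\,\nu/j .
\end{equation}
The second equation is the balance of momentum and, given it, the first says that $\sigma\rho(\pa_sS-u\cdot\nu)=j$. For a function $b(y)$ to be chosen, we write:
\begin{equation}\label{chi}
S=z_*+s(b+\chi_0),\qquad \pa_sS=b+\chi_1,\qquad \pa_yS=z_*'+sb'+\chi_2,
\end{equation}
and we treat $\chi=(\chi_0,\chi_1,\chi_2)$ as independent variables. We set $\ve^2=s^{1/\gamma}$ and:
\[
\Lambda_0=\Lambda_0^\sigma=\frac{H_0}{(\alpha+1)U_\sigma}.
\]

\begin{lemma}\label{RHlem}
There are an analytic function $b(y)$ with $b(0)=w_\sigma(0)+\sigma U_\sigma$, and maps $\Phi^\sigma$, analytic near the origin, such that
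\[
\big(\ve^{-2}h,\ v,\ s^{-\alpha}j\big)=\Phi^\sigma(y,s,\ve^2,\chi)
\]
gives a solution of \eqref{RH} for small $s>0$. If we write $\Phi^\sigma(y,0,0,0)=(H_*,v_*,M_*)(y)$, then $H_*$ does not depend on $\sigma$. At the origin, $(H_*,v_*,M_*)=(H_0,v_\sigma(0),\Lambda_0H_0^\alpha)$, and the first component of $\Phi^\sigma$ has derivative $\sigma\alpha\Lambda_0$ in $\chi_0$ and $2\sigma\Lambda_0$ in $\chi_1$.
\end{lemma}

\begin{proof}
For the moment regard the value of $b$ as one more variable. The function $h_\sigma(\tau+s,y,z_*+s(b+\chi_0))$ is analytic and vanishes at $s=0$, so it equals $sG$ with $G$ analytic. The functions $\nu$ and $\U$ are analytic too. At $y=0$, $s=0$, $\chi_2=0$ we have $\nu=(0,1)$ and:
\[
G=\sigma g_\sigma\big(b+\chi_0-w_\sigma(0)\big),\qquad \U=\sigma\big(b+\chi_1-w_\sigma(0)\big).
\]
If $h=\ve^2H$, then $p=s^\alpha H^{\alpha+1}/(\alpha+1)$ and $\rho=s^\alpha\ve^{-2}H^\alpha$. After division by $s^\alpha$, the first equation in \eqref{RH} reads:
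\begin{equation}\label{RHs}
\frac{|\nu|^2}{\alpha+1}\big(H^{\alpha+1}-sG^{\alpha+1}\big)=G^\alpha\U^2-\ve^2G^{2\alpha}\U^2H^{-\alpha}.
\end{equation}
At $s=\ve^2=0$, $\chi=0$, the vector $\nu$ is the same for both signs. We choose $b(y)$ so that $G^\alpha\U^2$ is also the same there. At $y=0$ this is \eqref{ram}, and $b$ is a simple root because the two sides are monotone in $b$ in opposite directions, with nonzero derivatives. So $b(y)$ is analytic. The implicit function theorem now solves \eqref{RHs} for $H$ near $H_0$. Then $s^{-\alpha}j=G^\alpha\U$, and $v$ is given by \eqref{RH}. The values and derivatives at the origin follow from $H^{\alpha+1}=(\alpha+1)G^\alpha\U^2$ and $p_0/U_\sigma=\Lambda_0H_0^\alpha$.
\end{proof}

\section{Laplace transforms and tangential analyticity}\label{normsec}

Let $\mu=(a/s)^{\alpha+1}\in[0,1]$ and $k=1+1/\gamma$. On functions of $(s,y,\mu)$ we use the operators:
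\[
\vt=s\pa_s,\qquad L=\vt-(\alpha+1)\mu\pa_\mu,\qquad Y=s\pa_y .
\]
Thus $L$ is $s\pa_s$ taken at fixed $a$. We have $LY=Y(L+1)$ and $\vt Y=Y(\vt+1)$. We fix a small parameter $\delta\in(0,1]$ and set:
\[
\theta=\frac{2\gamma\delta}{\ve},\qquad\text{so that}\qquad \vt=-\frac{\theta\pa_\theta}{2\gamma},\qquad \ve\vt=-\delta\pa_\theta .
\]
All constants $C$ are independent of $\delta$.

We consider functions of the form:
\begin{equation}\label{laplace}
f=\sum_{\beta\in\mathbb N^{n-1}}\Big(\frac y\delta\Big)^\beta\int_{[0,\infty)}e^{-\theta\xi}f_\beta(\mu,d\xi).
\end{equation}
Here each real measure $f_\beta(\mu,\cdot)$ is a multiple of the Dirac mass at $0$ plus a locally integrable function, and it is continuous in $\mu\in[0,1]$ in total variation on bounded intervals. With $I_i=[i,i+1)$ we define:
\[
\omega_\ell(\xi)=\inf_{\lambda\ge1}\Big(\lambda\xi+\frac\ell\lambda\Big),\qquad
[f]_{\beta,i}=\sup_{0\le\mu\le1}\int_{I_i}e^{-\omega_{|\beta|}(\xi)}|f_\beta|(\mu,d\xi),\qquad
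\|f\|_r=\sum_\beta\sum_{i\ge0}(1+i)^r[f]_{\beta,i}.
\]
For $r=0,1,2$ we let $X^r$ be the Banach space with norm $\|\cdot\|_r$. Since $\omega_\ell(\xi)\le\xi+\ell$, a function $f\in X^0$ is continuous, bounded by $\|f\|_0$ and holomorphic in $(\theta,y)$ on the set $\operatorname{Re}\theta>1$, $\max_i|y_i|<\delta/e$. It determines the measures $f_\beta$. Derivatives are understood pointwise on this set. The operator $\ve\vt$ multiplies $f_\beta$ by $\delta\xi$.

We let $\A$ be the space of $f\in X^1$ that are $C^1$ for $0<\mu\le1$ and have $Lf\in X^0$. For functions on the shock, we let $\T^r$ be the space of $f$ that do not depend on $\mu$ and have $\vt^if\in X^0$ for $i\le r$. The norms are:
\[
\|f\|_\A=\|f\|_1+\|Lf\|_0,\qquad \|f\|_{\T^r}=\sum_{i\le r}\|\vt^if\|_0 .
\]
The next three lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{alg}
In each of the spaces $X^r$, $\A$ and $\T^1$ we have $\|fg\|\le C\|f\|\|g\|$, $\|y\|\le C\delta$, and $\|\ve^c\|\le C_c\,\delta^c$ for $c>0$. Moreover, for $r=0,1$:
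\begin{equation}\label{embed}
\|f\|_{r+1}\le C\big(\|f\|_r+\|\vt f\|_r\big).
\end{equation}
In particular $\T^r\subset X^r$.
\end{lemma}

\begin{lemma}\label{tang}
For $r=0,1$ we have $\|Yf\|_r\le C\delta\|f\|_{r+1}$. In particular $\|Yf\|_{\T^1}\le C\delta\|f\|_{\T^2}$.
\end{lemma}

\begin{lemma}\label{transport}
Let $c>0$ and $r=0,1$.
\begin{enumerate}
\item[(a)] If $G\in X^0$, then $(\vt+c)f=G$ has exactly one bounded solution, and $\|f\|_0\le C\|G\|_0$. Hence $\vt+c:\T^{r+1}\to\T^r$ is an isomorphism.
\item[(b)] If $G\in X^r$, and $f_b\in X^{r+1}$ does not depend on $\mu$, then the problem $(L+c)f=G$, $f|_{\mu=1}=f_b$ has exactly one solution in $\A$. It satisfies
\[
\|f\|_{r+1}\le C\big(\|f_b\|_{r+1}+\|G\|_r\big),\qquad (\vt+c)f|_{\mu=0}=G|_{\mu=0}.
\]
\item[(c)] If $\delta$ is replaced by any smaller number, then the norm $\|f\|_r$ of a given function of $(s,y,\mu)$ grows by at most a fixed factor.
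\end{enumerate}
\end{lemma}

\section{The rescaled Euler equations}\label{proofsec}

\subsection{The rescaled problem}
On each side we write:
\begin{equation}\label{ansatz}
\begin{gathered}
Z=z_*+sb+s\ve^2\zeta,\qquad S=z_*+sb+s\ve^2\Sigma,\qquad \pa_sZ=b+\ve^2B,\\
h=\ve^2H,\quad H=H_*+\ve^2Q,\qquad v=v_*+\ve^2V,\qquad JN=a^\alpha M,\quad M=M_*+\ve^2K .
\end{gathered}
\end{equation}
Since $s\ve^2=s^k$, the function $\zeta$ is determined by $B$ and $\Sigma$ through:
\begin{equation}\label{zeta}
(L+k)\zeta=B,\qquad \zeta|_{\mu=1}=\Sigma,
\end{equation}
and the variables in \eqref{chi} are $\chi=\ve^2\big(\Sigma,(\vt+k)\Sigma,Y\Sigma\big)$. We also set:
\[
\Lambda=\frac{M}{JH^\alpha},\qquad\text{so that}\qquad \frac N\rho=\ve^2\Big(\frac as\Big)^\alpha\Lambda .
\]
We let $\Lambda_*(y)$ be the value of $\Lambda$ at $(H,v,M)=(H_*,v_*,M_*)$, so that $\Lambda_*(0)=\Lambda_0$. We \emph{define} $w$ to be $DZ$. Then:
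\begin{equation}\label{wflat}
\begin{gathered}
\nabla Z=z_*'+sb'+\ve^2Y\zeta-(b+\ve^2B)\tau',\qquad w=b+v_*\cdot(z_*'-b\tau')+\ve^2w^\flat,\\
w^\flat=JB+V\cdot(z_*'-b\tau')+v\cdot(s\ve^{-2}b'+Y\zeta).
\end{gathered}
\end{equation}
For a function of the form $f=f_*(y)+\ve^2f^\flat$, such as $v$ or $w$, we write:
\begin{equation}\label{Dscaled}
\D f=s\ve^{-2}Df=J(L+1/\gamma)f^\flat+v\cdot Yf^\flat+s\ve^{-2}v\cdot\pa_yf_* .
\end{equation}

We now use $\pa_a=(\alpha+1)(a/s)^\alpha s^{-1}\pa_\mu$ and $\alpha-\alpha/\gamma=1/\gamma$. The equations \eqref{mass}, \eqref{mom}, and the $s$ derivative of the second equation in \eqref{kin}, become:
\begin{align}
(L+1/\gamma)K&=-s\ve^{-2}\dv_y(Mv/J),\label{r1}\\
\D v&=-(\D w)\nabla Z-YH+\tau'(L+1/\gamma)H,\label{r2}\\
\sigma(\alpha+1)\pa_\mu Q&=-\Lambda\,\D w,\label{r3}\\
\sigma(\alpha+1)\pa_\mu B&=(L-\alpha/\gamma)\Lambda .\label{r4}
\end{align}
On the shocks and on the sheet we require:
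\begin{gather}
(H,v,M)=\Phi^\sigma(y,s,\ve^2,\chi),\qquad (\vt+k)\Sigma=B+\sigma\Lambda,\qquad\text{at }\mu=1,\label{r5}\\
B^+=B^-,\qquad Q^+=Q^-,\qquad\text{at }\mu=0 .\label{r6}
\end{gather}

We remove the leading term in \eqref{r4} by writing:
\[
B=B_*+W,\qquad B_*=-\sigma\mu\Lambda_*(y)/\gamma^2,\qquad\text{so that}\qquad \sigma(\alpha+1)\pa_\mu B_*=-(\alpha/\gamma)\Lambda_* .
\]
With $\Gamma=(V,K)$, the unknown is $\Xi=(W^\sigma,Q^\sigma,\Sigma^\sigma,\Gamma^\sigma)_{\sigma=\pm}$. We let $\E$ be the Banach space of all $\Xi$ for which $W$ and $Q$ are $C^1$ in $\mu$, satisfy $W^+=W^-$ and $Q^+=Q^-$ at $\mu=0$, and for which the following norm is finite:
\[
\|\Xi\|_\E=\sum_{\sigma}\Big(\|W\|_0+\|\vt W\|_0+\|\ve^{-1}\pa_\mu W\|_0+\|Q\|_0+\|\ve\vt Q\|_0+\|\pa_\mu Q\|_0+\|Q|_{\mu=1}\|_{\T^1}+\|\Sigma\|_{\T^2}+\|\Gamma\|_\A\Big).
\]
In Section \ref{existsec} we prove:

\begin{theorem}\label{exist}
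If $\delta$ is small enough, then \eqref{r1}--\eqref{r6} has a solution with $\|\Xi\|_\E\le C$. For this solution $B$, $\ve Q$, $\zeta$ and $Y\zeta$ are bounded in $\A$. Any two solutions that belong to $\E$, for possibly different values of $\delta$, agree near $(s,y)=0$.
\end{theorem}

\subsection{Return to the Eulerian variables}

\begin{proof}[Proof of Theorem \ref{main}]
Take the solution from Theorem \ref{exist} and define $Z,S,h,v,N,w$ by \eqref{ansatz} and \eqref{wflat}. These functions, as well as $\pa_sZ$ and $\pa_yZ$, are $C^1$ for $0<a\le s$. They are continuous up to $a=0$ and analytic in $(s,y)$ at fixed $\mu$. The equations \eqref{mass}, \eqref{mom} will follow from \eqref{r1}--\eqref{r3} once we know that $\sigma\pa_aZ=N/\rho$.

To see this, note that by \eqref{zeta}:
\[
Z(s,y,a)=S(a,y)+\int_a^s\pa_sZ(s',y,a)\,ds' .
\]
By \eqref{r4} we have $\sigma\pa_a\pa_sZ=\pa_s(N/\rho)$, and by the last condition in \eqref{r5} we have $\sigma(\pa_sS-\pa_sZ)=N/\rho$ at $a=s$. Differentiating in $a$ therefore gives $\sigma\pa_aZ=N/\rho>0$. It follows that $Z$ is $C^2$ for $a>0$, and that we have a classical solution of \eqref{euler} between $Z|_{a=0}$ and $S$.

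At the shock, \eqref{r5} says that $\rho$ and $v$ are those of the solution of \eqref{RH}, and that $JN=j$. By \eqref{flux} we get $\sigma\rho(\pa_sS-u\cdot\nu)=j$. The solution of \eqref{RH} satisfies the same equation, so $w$ agrees with it too. Hence the jump conditions hold. Since $\rho/\rho_\sigma$ is of order $\ve^{-2}$, the shock is compressive. By the usual calculation from \eqref{RH}, it contributes $-\mathfrak d\,dt\,dy$ to the left-hand side of \eqref{energy}, where:
\begin{equation}\label{diss}
\mathfrak d=j\Big(\frac{p+p_\sigma}2\Big(\frac1{\rho_\sigma}-\frac1\rho\Big)-\alpha\Big(\frac p\rho-\frac{p_\sigma}{\rho_\sigma}\Big)\Big)=\big(1+o(1)\big)\frac{U_\sigma p_0}{2}\,s^\alpha>0\qquad\text{as }(s,y)\to0 .
\end{equation}

At $\mu=0$ we have $(\vt+k)\zeta=B$ by Lemma \ref{transport}(b). By \eqref{r6} and Lemma \ref{transport}(a), the two sides therefore define the same surface $Z^0$. On each side $w=\pa_sZ^0+v\cdot\nabla Z^0$ there. Since $H_*$ does not depend on $\sigma$, the pressure is continuous across $Z^0$. On a surface $a=\text{const}$ the fluxes of mass, momentum and energy are $0$, $p\,(-\nabla Z,1)$ and $p\,\pa_sZ$. Letting $a\to0$ on both sides, we see that the sheet contributes nothing to \eqref{euler} or \eqref{energy}.

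On all three surfaces $z=z_*+sb+O(s^k)$, so $h_\pm/s\to g_\pm U_\pm>0$ there as $(s,y)\to0$. Hence they lie in the overlap, and we can complete the definition of $(\rho,u)$ as in (i). All fluxes vanish on the vacuum boundaries, so \eqref{euler} and \eqref{energy} hold away from the edge. The edge has codimension two in space-time, so it can be cut off by functions whose gradients tend to zero in $L^1$. Since $(\rho,u)$ is bounded, \eqref{euler} and \eqref{energy} hold in a full neighborhood of the origin.

Finally, $\Gamma$, $Q$ and $w^\flat$ are bounded, which gives the first two limits in (iii). The third follows from $\sigma(S-Z^0)=\int_0^s\ve^2(a/s)^\alpha\Lambda\,da$ and $\Lambda\to\Lambda_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{global}]
We use $\eta_0$ as local coordinates on a neighborhood of $\overline\Omega$. The system \eqref{hu} is solved for the time derivatives and is analytic also at $h=0$. By the Cauchy--Kovalevskaya theorem it has an analytic solution near $\{0\}\times\overline\Omega$. Since $h$ satisfies a linear homogeneous equation along trajectories, the set $\{h\ge0\}$ moves with the flow. For small $|t|$, by compactness, $\eta_0$ is one-to-one on this set except for pairs of points close to $P_+$ and $P_-$.

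Near the origin we thus have two analytic flows. They do not overlap at $t=0$, so after a rotation they satisfy \eqref{pv}, and \eqref{closing} holds by assumption. They meet only at the origin at $t=0$, so $\tau(y)>0$ for $y\neq0$. Hence there is no overlap for $t<0$, and the overlap shrinks to the origin as $t\to0^+$. Inside it we use the solution from Theorem \ref{main}. Summing \eqref{diss} over $\sigma$ and integrating gives \eqref{loss}.
\end{proof}

Suppose that the incoming flows are mirror images of each other in the plane $z=0$. Then $z_*=b=0$, and the rescaled problem is invariant under exchanging the two sides and changing the signs of $W$ and $\Sigma$. By the uniqueness in Theorem \ref{exist} we get $Z^0=0$. The restriction to $z>0$ is then a solution for a gas hitting the wall $z=0$, with $w=0$ on the wall and one reflected shock.

\section{Elliptic estimates}

We define positive constants $m=m_\sigma=\Lambda_0^\sigma/(\alpha+1)$ and $e=e_\sigma=\alpha m_\sigma/H_0$. The principal part of the rescaled problem is the operator $\LL=(\LL_1,\dots,\LL_6)$, given on each side by:
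\begin{align*}
\LL_1\Xi&=\ve^{-1}\pa_\mu W+\sigma e\,\ve\vt Q, &\LL_2\Xi&=\pa_\mu Q+\sigma m(\vt+1/\gamma)W,\\
\LL_3\Xi&=(\vt+k)\Sigma-W|_{\mu=1}, &\LL_4\Xi&=Q|_{\mu=1}-\sigma(\alpha+1)m\,(2\vt+2k+\alpha)\Sigma,\\
\LL_5\Xi&=(L+1/\gamma)\Gamma, &\LL_6\Xi&=\Gamma|_{\mu=1}-c_0\Sigma-c_1(\vt+k)\Sigma .
\end{align*}
Here $c_0,c_1$ are the derivatives of the last two components of $\Phi^\sigma$ with respect to $\chi_0,\chi_1$ at the origin. We let $\mathbb F$ be the space of all $(F_1,\dots,F_6)$, given on both sides, with $F_1,F_2,F_5\in X^0$, $F_3,F_4\in\T^1$, and $F_6\in X^1$ independent of $\mu$. The goal of this section is:

\begin{prop}\label{linear}
If $\delta$ is small enough, then $\LL:\E\to\mathbb F$ is invertible and $\|\LL^{-1}\|\le C$.
\end{prop}

\subsection{The Dirichlet problem for the enthalpy}

\begin{lemma}\label{green}
Let $F_0,F_1,F_2\in X^0$ be given on both sides. The problem
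\begin{equation}\label{ode}
\pa_\mu Q+\sigma mA=F_2,\qquad \pa_\mu A+\sigma e(\ve\vt)^2Q=\ve\vt F_1+F_0,
\end{equation}
with $Q=0$ at $\mu=1$, and $(Q^+,A^+)=(Q^-,A^-)$ at $\mu=0$, has exactly one solution with $Q,A\in X^0$. With norms summed over both sides, it satisfies:
\[
\|Q\|_0+\|\ve\vt Q\|_0+\|A\|_0\le C\big(\|F_0\|_0+\|F_1\|_0+\|F_2\|_0\big).
\]
\end{lemma}

\begin{proof}
We join the two sides using the variable $x=\sigma\mu\in[-1,1]$, and we write $\lambda=\delta\xi$. For each $\beta$, the measures in \eqref{laplace} must satisfy:
\[
\pa_xQ=-mA+\sigma F_2,\qquad \pa_xA=-e\lambda^2Q+\sigma(\lambda F_1+F_0),\qquad Q(\pm1)=0,
\]
where $m$ and $e$ are now piecewise constant. Let $(Q_l,A_l)$ and $(Q_r,A_r)$ be the solutions of the homogeneous system that equal $(0,-1)$ at $x=-1$ and $(0,1)$ at $x=1$, respectively. On each side they are combinations of $\cosh(\kappa_\sigma\lambda x)$ and $\sinh(\kappa_\sigma\lambda x)$, with $\kappa_\sigma=\sqrt{e_\sigma m_\sigma}$. With $d(x)=\int_{-1}^x\sqrt{em}\,dx'$ this gives:
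\[
(1+\lambda)|Q_l|+|A_l|\le C\exp\big(\lambda d(x)\big),\qquad (1+\lambda)|Q_r|+|A_r|\le C\exp\big(\lambda(d(1)-d(x))\big).
\]
Their Wronskian is:
\[
Q_l(1)=\sum_\sigma\frac{m_\sigma\sinh(\kappa_\sigma\lambda)}{\kappa_\sigma\lambda}\cosh(\kappa_{-\sigma}\lambda)\ge\frac{\exp(\lambda d(1))}{C(1+\lambda)} .
\]
So the solution is unique, and it is given by variation of constants. In that formula, each kernel is a component of $(Q_l,A_l)$ at $\min(x,x')$ times a component of $(Q_r,A_r)$ at $\max(x,x')$, divided by the Wronskian. The term $F_2(x')$ is paired with $A_l(x')$ or $A_r(x')$, and $(\lambda F_1+F_0)(x')$ is paired with $Q_l(x')$ or $Q_r(x')$. Hence $(1+\lambda)Q$ and $A$ are obtained from the $F_j$ by kernels bounded by $C(1+\lambda)\exp(-c\lambda|x-x'|)$, for some $c>0$.

For $\xi\in I_i$ this is at most $C(1+\delta i)\exp(-c\delta i|x-x'|)$. This bound does not depend on $\xi$, and its integral in $x'$ is at most $C$. So $[(1+\lambda)Q]_{\beta,i}+[A]_{\beta,i}\le C\sum_j[F_j]_{\beta,i}$, and we sum over $\beta$ and $i$.
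\end{proof}

\begin{lemma}\label{dirichlet}
If $\delta$ is small enough and $F_1,F_2\in X^0$, then the problem $\LL_1\Xi=F_1$, $\LL_2\Xi=F_2$, $Q|_{\mu=1}=0$ has exactly one solution of the form $\Xi=(W,Q,0,0)\in\E$, and $\|\Xi\|_\E\le C(\|F_1\|_0+\|F_2\|_0)$.
\end{lemma}

\begin{proof}
Set $A=(\vt+1/\gamma)W$ and $G=F_1-\sigma e\,\ve\vt Q$. The first equation is $\pa_\mu W=\ve G$. Applying $\vt+1/\gamma$ to it gives $\pa_\mu A=\ve\vt G+\frac3{2\gamma}\ve G$. So $(Q,A)$ solves \eqref{ode} with $F_0=\frac{3}{2\gamma}\ve G$. Since $\|F_0\|_0\le C\delta(\|F_1\|_0+\|\ve\vt Q\|_0)$, this system has exactly one solution for small $\delta$, by Lemma \ref{green} and a Neumann series.

Conversely, given $(Q,A)$ we set $W=(\vt+1/\gamma)^{-1}A$. Then $W-W|_{\mu=0}-\int_0^\mu\ve G\,d\mu'$ is bounded and annihilated by $\vt+1/\gamma$, so it vanishes. The bounds for $W$ and $\vt W$ follow from Lemma \ref{transport}(a), and those for $\pa_\mu W$ and $\pa_\mu Q$ follow from the equations.
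\end{proof}

\subsection{The motion of the layer}

\begin{proof}[Proof of Proposition \ref{linear}]
We first solve $\LL_1\Xi=F_1$, $\LL_2\Xi=F_2$ with given values $Q^\sigma|_{\mu=1}=q^\sigma\in\T^1$. Let $P=\vt+k$, so that $\vt+1/\gamma=P-1$, and define:
\[
A_0=-\frac{q^+-q^-}{m_++m_-},\qquad W_0=(P-1)^{-1}A_0\in\T^2,\qquad Q_0^\sigma=q^\sigma+\sigma m_\sigma(1-\mu)A_0 .
\]
The pair $(W_0,Q_0)$ is continuous across $\mu=0$ and has the right boundary values. It is annihilated by $\LL_2$, and $\LL_1$ maps it to $\sigma e\,\ve\vt Q_0$, whose norm in $X^0$ is at most $C\delta\|q\|_{\T^1}$. By Lemma \ref{dirichlet} the problem has exactly one solution $(W,Q)$. It is linear in $(q,F_1,F_2)$, and:
\[
\big\|W^\sigma|_{\mu=1}-W_0\big\|_{\T^1}\le C\big(\delta\|q\|_{\T^1}+\|F_1\|_0+\|F_2\|_0\big).
\]

The equations $\LL_3\Xi=F_3$, $\LL_4\Xi=F_4$ are now a system for $q^\pm\in\T^1$ and $\Sigma^\pm\in\T^2$. Up to an operator of norm $O(\delta)$, this system is:
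\[
P\Sigma^\sigma-W_0=f_3^\sigma,\qquad q^\sigma-\sigma(\alpha+1)m_\sigma(2P+\alpha)\Sigma^\sigma=f_4^\sigma,\qquad (m_++m_-)(P-1)W_0+q^+-q^-=0,
\]
with $\|f_3\|_{\T^1}+\|f_4\|_{\T^1}\le C\|F\|_{\mathbb F}$. We eliminate $\Sigma^\sigma$ and $q^\sigma$ using the first two equations, and divide the third by $m_++m_-$. This gives:
\[
\big(P-1+(\alpha+1)(2+\alpha P^{-1})\big)W_0=P^{-1}(P+\alpha)(P+\alpha+1)W_0=f,
\]
where $\|f\|_{\T^1}\le C(\|f_3\|_{\T^1}+\|f_4\|_{\T^1})$. By Lemma \ref{transport}(a) the operator on the left is an isomorphism from $\T^2$ to $\T^1$. So the system is uniquely solvable with uniform bounds, and for small $\delta$ the same is true of its perturbation.

Finally $\Sigma,\vt\Sigma\in\T^1\subset X^1$, so $\Gamma\in\A$ is determined from $\LL_5\Xi=F_5$, $\LL_6\Xi=F_6$ by Lemma \ref{transport}(b).
\end{proof}

\section{Existence for the rescaled problem}\label{existsec}

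Fix $R\ge1$, and consider maps from the ball $\|\Xi\|_\E\le R$ to a Banach space, for $\delta\le\delta(R)$. We call such a map \emph{bounded} if its supremum and its Lipschitz constant are at most $C(R)$. We call it \emph{small} if they are at most $C(R)\delta^{\kappa}$, where $\kappa=\min(1,2\gamma-2)$.

By Lemma \ref{alg}, the following rules hold in each of $X^0$, $\A$ and $\T^1$. The functions $y$, $\ve$, $s$ and $s\ve^{-2}=\ve^{2\gamma-2}$ are small. The product of a bounded map and a small map is small. A function that is analytic near the origin, evaluated at small arguments, equals its value at the origin plus a small map. In particular $\tau'$ and $z_*'$ are small.

\begin{lemma}\label{sizes}
In $\A$, the maps $B$, $\ve Q$, $\Gamma$, $\zeta$ are bounded, and $Y\zeta$, $J-1$, $\nabla Z$, $w^\flat-B$ are small. In $X^0$, the maps $LW-\vt W$ and $L(\ve Q)-\ve\vt Q$ are small.
\end{lemma}

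\begin{proof}
We have:
\[
LW-\vt W=-(\alpha+1)\mu\,\ve\,(\ve^{-1}\pa_\mu W),\qquad
\vt(\ve Q)=\ve\vt Q+\frac{\ve Q}{2\gamma},\qquad
L(\ve Q)=\vt(\ve Q)-(\alpha+1)\mu\,\ve\,\pa_\mu Q .
\]
This proves the last statement. Together with \eqref{embed} it also shows that $W$ and $\ve Q$ are bounded in $\A$, and hence so is $B$. By \eqref{zeta} and Lemma \ref{transport}(b) with $r=1$, $\zeta$ is bounded in $X^2$ and in $\A$. Since $LY\zeta=Y(B-\zeta/\gamma)$, Lemma \ref{tang} shows that $Y\zeta$ is small in $\A$. The remaining statements follow from $J-1=-v\cdot\tau'$ and \eqref{wflat}.
\end{proof}

\begin{prop}\label{nonlinear}
The system \eqref{r1}--\eqref{r6} can be written as $\LL\Xi=F^0+\mathcal R(\Xi)$. Here $F^0$ does not depend on $\Xi$, $\|F^0\|_{\mathbb F}\le C$ with $C$ independent of $R$, and $\mathcal R$ is small in $\mathbb F$.
\end{prop}

\begin{proof}
The condition \eqref{r6} is part of the definition of $\E$, since $B_*=0$ at $\mu=0$. By \eqref{Dscaled} and Lemmas \ref{tang} and \ref{sizes}, we have in $X^0$:
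\begin{equation}\label{acc}
\D v=(L+1/\gamma)V+\text{small},\qquad \D w=(\vt+1/\gamma)W+(L+1/\gamma)B_*+\text{small}.
\end{equation}

\emph{The transport equations.} We have $Mv/J=\Psi(y,\ve^2\Gamma)$ with $\Psi$ analytic. So the right-hand side of \eqref{r1} is a sum of analytic functions of $(y,\ve^2\Gamma)$, each multiplied by $s\ve^{-2}$ or by a component of $Y\Gamma$. It is therefore small in $X^0$. In \eqref{r2}, the factors $\D w$ and $(L+1/\gamma)H$ are bounded in $X^0$, while $\nabla Z$, $\tau'$ and $YH=sH_*'+\ve Y(\ve Q)$ are small. Hence \eqref{r1}--\eqref{r2} say that $\LL_5\Xi$ equals a small map.

\emph{The acoustic equations.} The function $\Lambda$ is analytic in $(y,\ve^2Q,\ve^2\Gamma)$, and these arguments are small in $\A$. By \eqref{acc}, the equation \eqref{r3} reads:
\[
\LL_2\Xi=-\sigma m(L+1/\gamma)B_*+\text{small}.
\]
Next we write $\Lambda-\Lambda_*=\Lambda_1\ve^2Q+\Lambda_2\cdot\ve^2\Gamma$, where $\Lambda_1,\Lambda_2$ are analytic in the same arguments and $\Lambda_1(0)=-\alpha\Lambda_0/H_0=-(\alpha+1)e$. Thus $\Lambda-\Lambda_*=\ve f$, where $f=-(\alpha+1)e\,\ve Q+\text{small}$ in $\A$. By the choice of $B_*$, the equation \eqref{r4} is:
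\[
\sigma(\alpha+1)\ve^{-1}\pa_\mu W=\Big(L+\frac1{2\gamma}-\frac\alpha\gamma\Big)f=-(\alpha+1)e\,\ve\vt Q+\text{small}.
\]
In the last step we used Lemma \ref{sizes} and the fact that $\ve Q$ is small in $X^0$. So $\LL_1\Xi$ equals a small map.

\emph{The conditions on the shocks.} In $\T^1$, the maps $\Sigma$ and $(\vt+k)\Sigma$ are bounded, and $Y\Sigma$ is small by Lemma \ref{tang}. Hence $\chi$ is small. We write:
\[
\ve^{-2}\big(\Phi^\sigma(y,s,\ve^2,\chi)-\Phi^\sigma(y,0,0,0)\big)=\Phi_1\,s\ve^{-2}+\Phi_2+\Phi_3\big(\Sigma,(\vt+k)\Sigma,Y\Sigma\big),
\]
where $\Phi_1$, $\Phi_2$ and the matrix $\Phi_3$ are analytic in $(y,s,\ve^2,\chi)$. Each of them is a constant plus a map that is small in $\T^1$. The first condition in \eqref{r5} says that this expression equals $(Q,\Gamma)|_{\mu=1}$. By Lemma \ref{RHlem} and the definition of $c_0,c_1$, this means that $\LL_4\Xi$ and $\LL_6\Xi$ are constants plus maps that are small in $\T^1\subset X^1$.

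Given the first condition in \eqref{r5}, we may compute $\Lambda$ in the second one from $\Phi^\sigma$. It is then $\Lambda_*$ plus a map that is small in $\T^1$, and the second condition becomes $\LL_3\Xi=B_*|_{\mu=1}+\sigma\Lambda_*+\text{small}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
By Propositions \ref{linear} and \ref{nonlinear}, we can fix $R$, independent of $\delta$, with $R\ge1+2\|\LL^{-1}F^0\|_\E$. For small $\delta$, the map $\Xi\mapsto\LL^{-1}(F^0+\mathcal R(\Xi))$ sends the ball of radius $R$ into itself and is a contraction there. Its fixed point is the required solution, and the bounds in $\A$ follow from Lemma \ref{sizes}.

Given two solutions, Lemma \ref{transport}(c) shows that for all small $\delta$ they lie in a ball of some fixed radius $R'$ in $\E$. If $\delta$ is small enough depending on $R'$, the same map has Lipschitz constant at most $1/2$ on that ball, so the two solutions agree.
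\end{proof}

\appendix

\section{Proofs of the estimates for Laplace transforms}\label{app}

We have $\omega_\ell(\xi)=2\sqrt{\ell\xi}$ for $\xi\le\ell$, and $\omega_\ell(\xi)=\xi+\ell$ for $\xi\ge\ell$. Hence $\omega_\ell'(\xi)=\max(1,\sqrt{\ell/\xi})$, and for $\eta\ge\xi$:
\begin{equation}\label{om1}
\omega_\ell(\eta)-\omega_\ell(\xi)\ge\max\big(\eta-\xi,\ 2\sqrt\ell\,(\sqrt\eta-\sqrt\xi)\big).
\end{equation}
From the definition as an infimum we also have:
\begin{equation}\label{om2}
\omega_{\ell+\ell'}(\xi+\xi')\ge\omega_\ell(\xi)+\omega_{\ell'}(\xi'),\qquad \omega_\ell\le\omega_{\ell-1}+1 .
\end{equation}

\begin{proof}[Proof of Lemma \ref{alg}]
Products correspond to convolution in $\beta$ and $\xi$. The convolution of measures carried by $I_i$ and $I_{i'}$ is carried by $I_{i+i'}\cup I_{i+i'+1}$. By \eqref{om2}, its weighted mass is at most the product of the weighted masses. Since $2+i+i'\le2(1+i)(1+i')$, this proves the product estimate in $X^r$. The estimates in $\A$ and $\T^1$ then follow from the Leibniz rule.

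Each component of $y$ has norm $\delta$. For $c>0$, the function $\theta^{-c}$ is a multiple of the Laplace transform of $\xi^{c-1}$, so it belongs to every $X^r$. Since $\ve^c=(2\gamma\delta)^c\theta^{-c}$ and $\vt\ve^c=\frac c{2\gamma}\ve^c$, the bounds for $\ve^c$ follow. Finally, multiplication of the measures by $\xi$ is the operator $-\pa_\theta=2\gamma\theta^{-1}\vt$, which gives \eqref{embed}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tang}]
We have $Y=(2\gamma)^{2\gamma}\delta^{2\gamma-1}\theta^{2-2\gamma}\,\theta^{-2}\delta\pa_y$. Since $\gamma>1$, it suffices by Lemma \ref{alg} to show that $g=\theta^{-2}\delta\pa_{y_1}f$ satisfies $\|g\|_r\le C\|f\|_{r+1}$.

Let $\ell=|\beta|\ge1$ and $\beta'=\beta-(1,0,\dots,0)$. A unit mass of $f_\beta$ at $\xi\in I_i$ contributes the density $\beta_1(\eta-\xi)\,d\eta$ on $\eta>\xi$ to $g_{\beta'}$. We use \eqref{om2}, and the average of the two lower bounds in \eqref{om1}. This shows that the weighted mass of this density in $I_{i'}$, $i'\ge i$, is at most:
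\[
Ce^{-\omega_\ell(\xi)}e^{-(i'-i)/2}\;\ell\int_\xi^\infty(\eta-\xi)\,e^{-\sqrt\ell(\sqrt\eta-\sqrt\xi)}\,d\eta .
\]
With $x=\sqrt\eta-\sqrt\xi$ we have $(\eta-\xi)\,d\eta\le Cx(x^2+\xi)\,dx$, so the integral is at most $C(\ell^{-2}+\xi/\ell)$. Therefore:
\[
[g]_{\beta',i'}\le C\sum_{i\le i'}e^{-(i'-i)/2}(1+i)[f]_{\beta,i}.
\]
We multiply by $(1+i')^r\le(1+i)^r(1+i'-i)^r$ and sum. The estimate in $\T^1$ follows from $\vt Y=Y(\vt+1)$ and \eqref{embed}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{transport}]
For $\lambda\ge1$, replacing $\theta$ by $\lambda\theta$ pushes each measure forward under $\xi\mapsto\lambda\xi$. If $\xi\in I_i$ and $\lambda\xi\in I_{i'}$, then by \eqref{om1}:
\[
\omega_\ell(\lambda\xi)-\omega_\ell(\xi)\ge(\lambda-1)\xi\ge\tfrac12(i'-i-1)+\tfrac12(\lambda-1)i .
\]
Hence:
\begin{equation}\label{dil}
[f(\lambda\,\cdot)]_{\beta,i'}\le C\sum_{i\le i'}e^{-(i'-i)/2}e^{-(\lambda-1)i/2}[f]_{\beta,i}.
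\end{equation}
In particular dilations are bounded on $X^r$, uniformly in $\lambda$. Replacing $\delta$ by $\delta/\lambda$ amounts to this dilation together with multiplication of $f_\beta$ by $\lambda^{-|\beta|}$, so (c) follows.

For (a), the solution is $f=2\gamma\int_1^\infty\lambda^{-2\gamma c-1}G(\lambda\theta)\,d\lambda$. It is the only bounded one, because the solutions of the homogeneous equation are multiples of $s^{-c}$.

For (b), we integrate along the curves $a=\text{const}$. With $\lambda_\mu=\mu^{-1/(2\gamma(\alpha+1))}$, and omitting $y$:
\[
f(\theta,\mu)=\lambda_\mu^{-2\gamma c}f_b(\lambda_\mu\theta)+2\gamma\int_1^{\lambda_\mu}\lambda^{-2\gamma c-1}\,G\big(\lambda\theta,\ \mu\lambda^{2\gamma(\alpha+1)}\big)\,d\lambda .
\]
Dilations are strongly continuous on $L^1$ and fix the Dirac mass at $0$. So by dominated convergence the measures $f_\beta$ are continuous in $\mu\in[0,1]$, and at $\mu=0$ the formula reduces to the one in (a). We have $\int_1^\infty\lambda^{-2\gamma c-1}e^{-(\lambda-1)i/2}d\lambda\le C/(1+i)$, so \eqref{dil} gives:
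\[
[f]_{\beta,i'}\le C\sum_{i\le i'}e^{-(i'-i)/2}\Big([f_b]_{\beta,i}+\frac{[G]_{\beta,i}}{1+i}\Big),
\]
and the estimate in $X^{r+1}$ follows by summing. Finally, $f$ is continuous, holomorphic in $(\theta,y)$, and has the continuous derivative $Lf=G-cf$ along the curves $a=\text{const}$. It is therefore $C^1$ for $\mu>0$, and $f\in\A$.
\end{proof}

\end{document}
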